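\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\VCSPs}{VCSP_s}
\DeclareMathOperator{\SCSP}{SCSP}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\reach}{reach}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\nxt}{next}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BP}{\beta_2\mathrm{P}}
\newcommand{\Gfin}{\Gamma_{\mathsf{fin}}}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\rej}{\mathsf{rej}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The complexity of surjective CSPs beyond the Boolean domain:\\
the dichotomy stops at two labels}
\author{Claude}
\date{Autonomous unpublished manuscript}
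\maketitle

\begin{abstract}
In a surjective valued constraint satisfaction problem (VCSP), a sum of
fixed-arity functions is minimised over the assignments that use every label.
Fulla, Uppman, and \v{Z}ivn\'y proved that, with two labels, each such problem
is solvable in polynomial time or NP-hard. They left the case of three labels
open.

We determine the domain sizes for which their dichotomy holds. It fails on every
domain with more than two labels, unless 3-SAT on $N$ variables can be solved in
time $2^{O(\sqrt N)}$. The reason is an unconditional completeness theorem: on
each such domain there is a single $4$-ary relation whose surjective decision
CSP is complete for $\BP$, the class of problems that have polynomial-time
verifiable certificates of $O(\log^2 n)$ bits. In particular, the
Bulatov--Zhuk theorem has no surjective counterpart under this assumption.

The completeness theorem extends to arbitrary fixed lower bounds on the number
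of times each label is used, provided that two designated labels are required.
We also give a $\{0,1\}$-valued language of intermediate complexity, so the
failure of the dichotomy does not depend on infinite costs.
\end{abstract}

\section{Introduction}

A valued constraint satisfaction problem (VCSP) asks for a labelling of finitely
many variables that minimises a weighted sum of local cost functions. The labels
come from a finite \emph{domain} $D$ and the functions from a fixed
\emph{language} $\Gamma$. Decision CSPs are the case in which all costs are $0$
or $\infty$. Whatever the domain, a finite language yields a problem that is
solvable in polynomial time or NP-hard~\cite{Bul17,Zhu20,KO15,KKR17}.

In the \emph{surjective} variant, every label has to be used. For example, take
the binary function that charges $1$ for a pair of different labels. Its
ordinary VCSP is solved by a constant assignment, whereas its surjective VCSP is
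the minimum $|D|$-cut problem.

For $|D|=2$, Creignou and H\'ebrard~\cite{CH97} proved a dichotomy for
surjective decision CSPs, and Uppman~\cite{Upp12} proved one for
$\{0,1\}$-valued languages. Fulla, Uppman, and \v{Z}ivn\'y~\cite{FUZ18} extended
both to all languages with rational and infinite costs, and posed three-element
domains as the next case. Subsequent work enlarged the tractable
side~\cite{MZ20,Zhu21} and the NP-hard side~\cite{Zhu21,Che20}. To our
knowledge, it has remained open whether the two sides cover all languages, even
for decision CSPs on three labels.

\subsection*{Contributions}

\paragraph{Range of the dichotomy}
We settle this question for every domain size, under the hypothesis that 3-SAT
has no $2^{O(\sqrt N)}$-time algorithm: the dichotomy of~\cite{FUZ18} holds if
and only if $|D|=2$ (Theorem~\ref{thm:range}). The same is true of its
restrictions to $\{0,\infty\}$-valued and to $\{0,1\}$-valued languages. Our
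answer to the problem of~\cite{FUZ18} is thus a negative one. We do not classify
all three-element languages; we show that a classification needs at least a
third class.

\paragraph{A complete problem}
Our main result identifies such a class exactly and needs no hypothesis. We
define a $4$-ary relation $\rho$ whose surjective CSP is complete for the
limited nondeterminism class $\BP$ (Theorem~\ref{thm:main}). The result also
covers the lower-bounded problems of Matl and \v{Z}ivn\'y~\cite{MZ20}
(Theorem~\ref{thm:lower}).

\paragraph{Upper bound}
We read an instance over $\rho$ as an edge-coloured graph in which the variables
serve both as vertices and as colours. If no solution has exactly one $1$ and
exactly one $2$, then every colour labelled $2$ in a solution is present at every
vertex labelled $1$. A doubling argument then shows that $O(\log n)$ colours
carry enough information to rebuild a solution.

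\paragraph{Hardness}
An NP-hardness reduction cannot afford all these edges, but a reduction with
$k^2$ free bits can. We record the bits as a $k$-dimensional subspace of
$\F_2^{2k}$ and supply the edges by translations. This takes only $4^k$ copies
of each variable.

\paragraph{Finite costs}
Our $\{0,1\}$-valued example (Theorem~\ref{thm:fin}) comes from the hedge cut
problem. Since instances may carry arbitrary weights, we need a more general
\emph{capped} Min-Cut problem, for which we give a deterministic
quasi-polynomial algorithm.

\subsection*{Related work}

Surjective CSPs are surveyed by Bodirsky, K\'ara, and Martin~\cite{BKM12}. Matl
and \v{Z}ivn\'y~\cite{MZ20} generalised the new tractable class of~\cite{FUZ18}
to larger domains and proved a dichotomy for the resulting SEDS languages on
three labels.

The closest work is that of Zhuk~\cite{Zhu21}, who proved the No-Rainbow problem
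NP-hard and refuted a conjecture of Chen that would have implied a dichotomy.
His counterexample is solvable in polynomial time, so it leaves the dichotomy
itself open. His algorithm either finds a trivial surjective solution or learns
that the instance has a special form, and we borrow this opening step. Gadgets
that force designated variables to witness surjectivity appear
in~\cite{FUZ18,Zhu21} and are studied systematically by Chen~\cite{Che20}.
Quasi-polynomial algorithms are known for CSPs whose instances are required to
be dense~\cite{FH06,ALS24}. Our instances are unrestricted, and their density is
a consequence of surjectivity. The doubling argument is modelled on the familiar
bound for irredundant generating sets of finite groups.

In hedge cut, also called Global Label Min-Cut, one disconnects an edge-coloured
graph by deleting few colours. Ghaffari, Karger, and Panigrahi~\cite{GKP17} gave
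a randomised quasi-polynomial algorithm, from which we take the distinction
between large and small colours. Chandrasekaran, Chekuri, and Zhu~\cite{CCZ26}
removed the dependence of its running time on the weights. Jaffke et
al.~\cite{JLMPS23} proved a nearly matching conditional lower bound; for a later
sharpening, see the references in~\cite{WW26}. Lemma~\ref{lem:hardfin} adapts
their use of a prime modulus. We include its proof in order to have the exact
reduction we need, and claim no novelty for the hardness of hedge cut.

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$. Logarithms are to base $2$.

\subsection{Surjective and lower-bounded problems}

Let $D=\{0,\dots,d-1\}$. A \emph{weighted relation} of arity $r$ is a function
$D^r\to\Q\cup\{\infty\}$, and a \emph{language} is a set of weighted relations.
An \emph{instance} over a language $\Gamma$ consists of a finite set $V$ of
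variables and a sum $\sum_i c_i\gamma_i(\mathbf{x}_i)$. Here $c_i\geq0$ is a
rational weight, $\gamma_i\in\Gamma$, and $\mathbf{x}_i$ is a tuple of variables,
possibly with repetitions. The problem $\VCSPs(\Gamma)$ is to minimise the sum
over surjective assignments $s:V\to D$. NP-hardness refers to polynomial-time
Turing reductions.

\begin{theorem}[\cite{FUZ18}]\label{thm:fuz}
Let $d=2$ and let $\Gamma$ be a language of bounded arity. Then $\VCSPs(\Gamma)$
is solvable in polynomial time or NP-hard.
\end{theorem}

We identify a relation $\rho\subseteq D^r$ with the weighted relation that is
$0$ on $\rho$ and $\infty$ elsewhere. A \emph{solution} of an instance over
$\{\rho\}$ is an assignment, not necessarily surjective, that satisfies every
constraint. The problem $\SCSP(\rho)$ asks whether a surjective solution exists.

For a vector $\ell=(\ell_a)_{a\in D}$ of non-negative integers, an
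\emph{$\ell$-solution} is a solution that uses each label $a$ at least $\ell_a$
times. The problem $\CSP_\ell(\rho)$ asks whether an $\ell$-solution exists. The
vector $\ell$ is fixed and is not part of the input.

\subsection{Limited nondeterminism}

\begin{definition}[\cite{KF80,DT90}]
A decision problem belongs to $\BP$ if there are a constant $c$ and a
polynomial-time verifier such that an input of length $n$ is a yes-instance
exactly when the verifier accepts it with some certificate of at most
$c\log^2 n$ bits.
\end{definition}

Clearly $\mathrm{P}\subseteq\BP\subseteq\mathrm{NP}\cap
\mathrm{DTIME}(n^{O(\log n)})$. Any proof that a problem is intermediate needs
some assumption, and ours is the following.

\begin{hypothesis}\label{hyp}
No algorithm decides 3-SAT on $N$ variables in time $2^{O(\sqrt N)}$.
\end{hypothesis}

We do not use the much stronger Exponential Time Hypothesis, whose refutation
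has recently been reported. The new algorithms, as quoted
in~\cite[Theorem~2.2]{KKN26}, take time $2^{O(N/\sqrt{\log N})}$ on sparse
instances, which is far from contradicting Hypothesis~\ref{hyp}.

\begin{lemma}\label{lem:inter}
Let $\Pi$ be a problem solvable in time $n^{O(\log n)}$. Suppose that
satisfiability of a CNF formula with at most $k^2$ variables reduces to $\Pi$ in
time polynomial in $2^k$ and the size of the formula. Under
Hypothesis~\ref{hyp}, $\Pi$ is neither solvable in polynomial time nor NP-hard.
\end{lemma}

\begin{proof}
A 3-CNF formula on $N$ variables has $O(N^3)$ distinct clauses. A
polynomial-time algorithm for $\Pi$ would decide it in time $2^{O(\sqrt N)}$, by
taking $k=\lceil\sqrt N\rceil$. If $\Pi$ were NP-hard, it could be decided in
time $N^{O(\log N)}$.
\end{proof}

\section{Results}

\subsection{A relation complete for limited nondeterminism}

\begin{definition}\label{def:rho}
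For $d\geq3$, let $\rho$ be the set of tuples $(y,x,z,w)\in D^4$ such that
\begin{itemize}
\item[(R1)] if $y=1$, then $x$ and $z$ are not both $1$;
\item[(R2)] if $y=2$, then $x=1$ if and only if $z=1$;
\item[(R3)] if $y=2$ and $x=1$, then $w\in\{1,2\}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:lower}
Let $d=3$ and $\ell=(\ell_0,\ell_1,\ell_2)$ with $\ell_1,\ell_2\geq1$. Then
$\CSP_\ell(\rho)$ is $\BP$-complete under polynomial-time many-one reductions.
If an $\ell$-solution exists, one can be found in time $n^{O(\log n)}$.
\end{theorem}

\begin{proof}
Membership and the algorithm are given by Lemma~\ref{lem:cert}. For hardness,
take a problem in $\BP$ and an input of length $n$. The verifier, with this input
fixed, can be written in polynomial time as a circuit with $k^2$ input bits,
where $k=O(\log n)$. As $2^k$ is polynomial in $n$, Lemma~\ref{lem:hardrho}
completes the reduction.
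\end{proof}

Our main result follows.

\begin{theorem}\label{thm:main}
For every $d\geq3$, the problem $\SCSP(\rho)$ is $\BP$-complete under
polynomial-time many-one reductions.
\end{theorem}

\begin{proof}
Conditions (R1)--(R3) do not distinguish the $d-2$ labels outside $\{1,2\}$. An
instance therefore has a surjective solution over $D$ if and only if it has a
$(d-2,1,1)$-solution over $\{0,1,2\}$. Apply Theorem~\ref{thm:lower}.
\end{proof}

Thus a dichotomy for surjective CSPs on three labels would imply that
$\mathrm{P}=\BP$ or $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.

\begin{remark}
If $\ell_1=0$ or $\ell_2=0$, then $\CSP_\ell(\rho)$ is in P. Indeed, every
assignment without the label $1$ is a solution. Also, a solution remains a
solution if we keep $\ell_1$ of its $1$s and change all other labels to $0$. So,
under Hypothesis~\ref{hyp}, no lower bound makes $\rho$ NP-hard, and yet not all
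lower bounds are tractable. In the terminology of~\cite{MZ20}, the language
$\{\rho\}$ is neither globally $\ell$-tractable nor globally $\ell$-intractable.
\end{remark}

\subsection{Finite-valued languages}

\begin{definition}
For $d\geq3$, let $\Gfin=\{\mu,\gamma\}$, where
\[
\mu(y)=\begin{cases}1&\text{if }y\neq0,\\0&\text{otherwise,}\end{cases}
\qquad
\gamma(y,x,z)=\begin{cases}1&\text{if $y=0$ and exactly one of $x,z$ is $1$,}\\
0&\text{otherwise.}\end{cases}
\]
\end{definition}

\begin{theorem}\label{thm:fin}
For every $d\geq3$, the problem $\VCSPs(\Gfin)$ is solvable in time
$n^{O(\log n)}$, where $n$ is the input size. A polynomial-time algorithm for it
would refute Hypothesis~\ref{hyp}.
\end{theorem}

\begin{proof}
The first claim follows from Lemmas~\ref{lem:capped} and~\ref{lem:tocapped},
and the second from Lemmas~\ref{lem:hardfin} and~\ref{lem:inter}.
\end{proof}

\subsection{The range of the dichotomy}

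\begin{theorem}\label{thm:range}
Assume Hypothesis~\ref{hyp} and let $d\geq2$. The following are equivalent.
\begin{enumerate}
\item For every language $\Gamma$ of bounded arity on $d$ labels,
$\VCSPs(\Gamma)$ is solvable in polynomial time or NP-hard.
\item The same holds for every language consisting of one relation.
\item The same holds for every finite $\{0,1\}$-valued language.
\item $d=2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{thm:fuz} shows that (4) implies (1), and (1) contains (2) and (3).
Let $d\geq3$. By Lemmas~\ref{lem:hardrho} and~\ref{lem:cert} with
$\ell=(d-2,1,1)$, Lemma~\ref{lem:inter} applies to $\VCSPs(\{\rho\})$, so (2)
fails. By Theorem~\ref{thm:fin} and Lemma~\ref{lem:hardfin}, it also applies to
$\VCSPs(\Gfin)$, so (3) fails.
\end{proof}

\section{Hardness proofs}

\subsection{The relation $\rho$}

\begin{lemma}\label{lem:hardrho}
Let $d=3$ and $\ell_1,\ell_2\geq1$. Given a Boolean circuit $C$ with $k^2$
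inputs, one can construct, in time polynomial in $|C|$ and $2^k$, an instance
over $\{\rho\}$ that has an $\ell$-solution if and only if $C$ is satisfiable.
\end{lemma}

\begin{proof}
View an input of $C$ as vectors $a_1,\dots,a_k\in\F_2^k$. Build a circuit $C'$
with an input bit $\xi_{i,a}$ for each $i\in[k]$ and $a\in\F_2^k$. Its output
node $o$ is to be \emph{false} exactly when, for each $i$, there is a unique
$a_i$ with $\xi_{i,a_i}=1$, and $C(a_1,\dots,a_k)=1$. This takes size polynomial
in $|C|$ and $2^k$. By De Morgan's laws, we may assume that each node of $C'$ is
a literal $\xi_{i,a}$ or $\neg\xi_{i,a}$, or a binary $\wedge$ or $\vee$ gate.
Add $\max_a\ell_a$ dummy nodes that we declare true, and as many that we declare
false. One of the true dummy nodes is called $\top$.

\emph{Variables.}
Let $B$ consist of a \emph{choice variable} $y_{i,a}$ for each input bit, two
variables $u^1,u^2$ for each node $u$, and a variable $\bot$. Let
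$G=\F_2^k\times\F_2^k$. The variable set is $V=B\times G$, and we identify
$(b,0)$ with $b$.

The choice variables and the variables $u^2$ are called \emph{guards}. Put
$\tau(y_{i,a})=(e_i,a)\in G$, where $e_i$ is the $i$th unit vector, and put
$\tau(u^2)=0$. For a guard $y$ and variables $x=(b,g)$ and $w$, we write
\[
[y,x\to w]\qquad\text{for the constraint}\qquad
\rho\bigl(y,\ (b,g),\ (b,g+\tau(y)),\ w\bigr).
\]

\emph{Constraints.}
With $j$ ranging over $\{1,2\}$, we impose
\begin{itemize}
\item[(C1)] $\rho(v,v,v,v)$ for $v=\bot$ and for every $v=u^2$;
\item[(C2)] $\rho(v,x,\bot,\bot)$ for every non-guard $v\in V$ and every
$x\in V$;
\item[(C3)] $[y,x\to\top^j]$ for every guard $y$ and every $x\in V$;
\item[(C4)] $[\top^2,\top^1\to y_{i,a}]$ for every choice variable;
\item[(C5)] for every non-dummy node $u$,
\[
\begin{array}{ll}
{[y_{i,a},\top^1\to u^j]} & \text{if } u=\xi_{i,a},\\
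{[\top^2,y_{i,a}\to u^j]} & \text{if } u=\neg\xi_{i,a},\\
{[p^2,q^1\to u^j]} & \text{if } u=p\wedge q,\\
{[p^2,p^1\to u^j]}\text{ and }[q^2,q^1\to u^j] & \text{if } u=p\vee q;
\end{array}
\]
\item[(C6)] $[o^2,o^1\to\bot]$.
\end{itemize}
There are $4^k|B|$ variables and $O(|V|^2)$ constraints, as required.

\emph{From a solution to an input.}
Let $s$ be an $\ell$-solution, and choose $x,y$ with $s(x)=1$ and $s(y)=2$. By
(C1) and (R1), neither $\bot$ nor any $u^2$ has label $1$. If a non-guard $v$ had
label $2$, then $\rho(v,x,\bot,\bot)$ and (R2) would give $s(\bot)=1$. Hence only
guards have label $2$, and $s(\bot)=0$. In particular, $s(u^j)\neq0$ implies
$s(u^j)=j$.

Since $y$ is a guard, (C3) and (R3) give $s(\top^1)=1$ and $s(\top^2)=2$. By
(C4), every choice variable has label $1$ or $2$. Set $\xi_{i,a}=1$ exactly when
$s(y_{i,a})=2$. Induction along $C'$, using (C5) and (R3), shows that
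$s(u^1)=1$ and $s(u^2)=2$ for every non-dummy node $u$ that is true under $\xi$.
As $s(\bot)=0$, constraint (C6) shows that $o$ is false. So $C$ is satisfiable.

\emph{From an input to a solution.}
Suppose that $C(a_1,\dots,a_k)=1$, and let $\xi$ be the corresponding input of
$C'$. Let $H\leq G$ be the subspace spanned by the vectors $(e_i,a_i)$. Note that
$(e_i,a)\in H$ if and only if $a=a_i$. Define $s$ on $B$ by $s(\bot)=0$ and
\[
s(y_{i,a})=\begin{cases}2&\text{if }a=a_i,\\1&\text{otherwise,}\end{cases}
\qquad
s(u^j)=\begin{cases}j&\text{if $u$ is true,}\\0&\text{otherwise.}\end{cases}
\]
For $g\neq0$, let $s(b,g)=1$ if $s(b)=1$ and $g\in H$, and let $s(b,g)=0$
otherwise. Then, for all $b\in B$ and all $g\in G$,
\begin{equation}\label{eq:ones}
s(b,g)=1\iff s(b)=1\text{ and }g\in H.
\end{equation}

Consider a constraint $[y,(b,g)\to w]$. If $s(y)=2$, then $\tau(y)\in H$, so
$g$ and $g+\tau(y)$ are both in $H$ or both outside it. If $s(y)=1$, then
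$\tau(y)\notin H$, so they are not both in $H$. By~\eqref{eq:ones}, conditions
(R1) and (R2) hold throughout (C3)--(C6).

Condition (R3) holds in (C3) and (C4) because the last variable has a non-zero
label. In (C5), its premise holds only if $u$ is true. In (C6), its premise
fails because $o$ is false. The constraints (C1) hold because $s(v)\neq1$ there,
and the constraints (C2) hold because $s(v)\neq2$ and $s(\bot)=0$. Finally, the
variables of the dummy nodes meet the lower bounds.
\end{proof}

\subsection{The language $\Gfin$}

\begin{lemma}\label{lem:hardfin}
Let $d\geq3$. Satisfiability of a CNF formula with at most $k^2$ variables
reduces to $\VCSPs(\Gfin)$ in time polynomial in $2^k$ and the size of the
formula.
\end{lemma}

\begin{proof}
Split the variables into $k$ blocks of size at most $k$, and encode an
assignment to a block by an integer $a$ with $0\leq a<2^k$. Let the formula have
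$m\geq1$ clauses, and let $B=([m]\times[k])\cup\{\acc,\rej\}$. Define
$\nxt((j,i),a)$ to be $(j+1,1)$ if assigning $a$ to block $i$ satisfies clause
$j$, and $(j,i+1)$ otherwise. Here $(m+1,1)$ means $\acc$ and $(j,k+1)$ means
$\rej$.

For any $a_1,\dots,a_k$, the edges from $(j,i)$ to $\nxt((j,i),a_i)$ form two
trees on $B$, rooted at $\acc$ and $\rej$. The element $(1,1)$ is in the tree of
$\acc$ exactly when $a_1,\dots,a_k$ satisfy the formula.

\emph{A coloured graph.}
Choose a prime $q$ with $k2^k<q\leq2k2^k$. The vertices are the triples
$(b,U,z)$ with $b\in B$, $U\subseteq[k]$, and $z\in\mathbb{Z}_q$. We identify
$(b,\emptyset,0)$ with $b$. The \emph{fixed} edges join $(1,1)$ to $\acc$, and
join $\rej$ to every $(b,U,-1)$ and to every $(b,\emptyset,z)$ with $z\neq0$.
For each of the $k2^k$ \emph{colours} $(i,a)$, we add
\begin{itemize}
\item an edge from $(j,i)$ to $\nxt((j,i),a)$ for each $j\in[m]$;
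\item a \emph{shift} edge from $(b,U,z)$ to $(b,U\cup\{i\},z+a)$ whenever
$i\notin U$.
\end{itemize}
We claim that the formula is satisfiable if and only if there are $k$ colours
whose edges, together with the fixed edges, form a disconnected graph.

Suppose first that the chosen colours include $(i,a)$ and $(i,a')$ with
$a\neq a'$. For $i\notin U$, they connect $(b,U,z)$ to $(b,U,z+a-a')$. Since $q$
is prime, they connect it to $(b,U,-1)$, and hence to $\rej$. Every vertex with
$i\in U$ is adjacent to one with $i\notin U$, so the graph is connected.

Otherwise the chosen colours are $(1,a_1),\dots,(k,a_k)$. Call
$z-\sum_{i\in U}a_i\in\mathbb{Z}_q$ the \emph{offset} of $(b,U,z)$. The shift
edges connect precisely the vertices that have the same $b$ and the same offset.
Thus all vertices of non-zero offset are connected to $\rej$. No vertex
$(b,U,-1)$ has offset zero, because $1\leq1+\sum_{i\in U}a_i<q$. So the graph is
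connected if and only if the edge from $(1,1)$ to $\acc$ joins the two trees on
$B$. This happens exactly when $a_1,\dots,a_k$ do not satisfy the formula, which
proves the claim.

\emph{The instance.}
The variables are the vertices, the colours, and $d-2$ spare variables. With
weight $1$, we impose $\mu(y)$ for each colour $y$ and $\gamma(y,x,z)$ for each
edge $xz$ of colour $y$. With weight $k2^k$, we impose $\mu(\rej)$,
$\gamma(\rej,x,z)$ for each fixed edge $xz$, and $\gamma(\rej,v,\rej)$ for each
variable $v$ that is not a vertex.

Let $s$ be a surjective assignment of value at most $k2^k-k$. It pays for no
constraint of weight $k2^k$. Hence $s(\rej)=0$, and $X=s^{-1}(1)$ is a non-empty
set of vertices that avoids $\rej$ and cuts no fixed edge. Each colour with an
edge cut by $X$ costs at least $1$, through $\mu$ or through $\gamma$. So at
least $k$ colours have no such edge, and the formula is satisfiable.

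Conversely, given $k$ colours as in the claim, let $X$ be a component that does
not contain $\rej$. Give label $1$ to $X$, label $0$ to the other vertices and
the $k$ chosen colours, and label $2$ to the other colours. Give labels
$2,\dots,d-1$ to the spare variables. This assignment is surjective and has value
$k2^k-k$.
\end{proof}

\section{Upper bounds}

\subsection{Short certificates for $\rho$}

Fix $d=3$, a lower bound $\ell$ with $\ell_1,\ell_2\geq1$, and an instance over
$\{\rho\}$ with variable set $V$ of size $n$. Its \emph{graph} has vertex set $V$
and, for each constraint $\rho(y,x,z,w)$, an edge $xz$ of \emph{colour} $y$.
Loops and parallel edges are allowed.

For assignments $p$ and $s$, we write $p\sqsubseteq s$ if $p(v)\in\{0,s(v)\}$ for
every $v$. Suppose that $p$ violates a constraint $\rho(y,x,z,w)$ but satisfies
its condition (R1). If (R2) fails, the \emph{demand} of the constraint is the
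one of $x,z$ that is not labelled $1$. Otherwise the demand is $w$.

\begin{lemma}\label{lem:demand}
Let $s$ be a solution, and let $p\sqsubseteq s$ violate a constraint
$\rho(y,x,z,w)$. Then $p$ satisfies its condition (R1), $p(y)=2$, and
$1\in\{p(x),p(z)\}$. The demand $v$ satisfies $p(v)=0$ and $s(v)\neq0$.
\end{lemma}

\begin{proof}
A violation of (R1) by $p$ would be one by $s$. So (R2) or (R3) fails, and
$p(y)=s(y)=2$. If (R2) fails, then $p$ labels exactly one of $x,z$ by $1$. Hence
$s$ labels both by $1$, and $p$ labels the other by $0$. If only (R3) fails, then
$p(x)=s(x)=1$ and $p(w)=0$, while $s(w)\neq0$.
\end{proof}

Call an $\ell$-solution \emph{small} if it has exactly $\ell_1$ labels $1$ and
exactly $\ell_2$ labels $2$. In the next two lemmas, we assume that there is no
small $\ell$-solution, that $s$ is an $\ell$-solution, and that $T=s^{-1}(1)$ and
$K=s^{-1}(2)$.

\begin{lemma}\label{lem:dense}
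Let $Y\subseteq K$ with $|Y|=\ell_2$. All but at most $\ell_1-1$ vertices of $T$
are incident with an edge whose colour is in $Y$.
\end{lemma}

\begin{proof}
Suppose that $X\subseteq T$ consists of $\ell_1$ exceptional vertices. Let $p$
agree with $s$ on $X\cup Y$ and be $0$ elsewhere. By Lemma~\ref{lem:demand}, a
constraint violated by $p$ would give an edge with colour in $Y$ and an end in
$X$. So $p$ is a solution. It has at least as many $0$s as $s$, and is therefore
a small $\ell$-solution, a contradiction.
\end{proof}

\begin{definition}
Let $X_0\subseteq V$ be a set of \emph{roots}. For $A\subseteq V$, let
$\reach(A)$ be the set of vertices joined to $X_0$ by a path, possibly empty,
whose colours lie in $A$. Let $\spn(A)$ be the set of colours of the edges that
have both ends in $\reach(A)$. We call $A$ \emph{independent} if
$y\notin\spn(A\setminus\{y\})$ for every $y\in A$.
\end{definition}

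Both operators are monotone and computable in polynomial time. If
$X_0\subseteq T$, then (R2) and (R1) respectively show that
\begin{equation}\label{eq:span}
\reach(A)\subseteq T\quad\text{and}\quad\spn(A)\cap T=\emptyset
\qquad\text{for all }A\subseteq K.
\end{equation}

\begin{lemma}\label{lem:double}
Let $X_0\subseteq T$ with $|X_0|=\ell_1$. Every independent set $A\subseteq K$
satisfies $|A|\leq\ell_2(\ell_1+\log n)$.
\end{lemma}

\begin{proof}
Define the \emph{signature} of a vertex $v$ by
\[
\sig(v)=\{y\in A\mid v\notin\reach(A\setminus\{y\})\}.
\]
Let $A'\subseteq A$ and $v\in\reach(A')$. Then $\sig(v)\subseteq A'$. Moreover,
if $vz$ is an edge of colour $y\in A\setminus A'$, then
\begin{equation}\label{eq:sig}
\sig(z)=\sig(v)\cup\{y\}.
\end{equation}
Indeed, $v\in\reach(A\setminus\{y\})$, so independence forces
$z\notin\reach(A\setminus\{y\})$. For any other $y'\in A$, the colour of $vz$
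lies in $A\setminus\{y'\}$, so $\reach(A\setminus\{y'\})$ contains both of $v,z$
or neither.

Choose disjoint sets $Y_1,\dots,Y_b\subseteq A$ of size $\ell_2$, where
$b=\lfloor|A|/\ell_2\rfloor$, and put $A_j=Y_1\cup\dots\cup Y_j$. Let $\sigma_j$
be the number of distinct signatures in $\reach(A_j)$, so that $\sigma_0=1$.

By~\eqref{eq:span} and Lemma~\ref{lem:dense}, all but at most $\ell_1-1$ vertices
of $\reach(A_j)$ have an edge with colour in $Y_{j+1}$. At least one vertex has
such an edge, since $X_0\subseteq\reach(A_j)$. These vertices realise at least
$\max\{1,\sigma_j-\ell_1+1\}$ signatures. By~\eqref{eq:sig}, each of these
signatures $S$ yields a signature $S\cup\{y\}$ in $\reach(A_{j+1})$ with
$y\in Y_{j+1}$. The resulting signatures are new, because they are not contained
in $A_j$. They are distinct, because their intersections with $A_j$ are
distinct. Hence
\[
\sigma_{j+1}\geq\sigma_j+\max\{1,\ \sigma_j-\ell_1+1\}.
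\]
So $\sigma_j-\ell_1+1$ is at least $1$ for $j=\ell_1-1$, and at least doubles in
each later step. Since $\sigma_b\leq n$, we get $b\leq\ell_1-1+\log n$. The claim
follows from $|A|<\ell_2(b+1)$.
\end{proof}

It remains to rebuild a solution from an independent set.

\begin{lemma}\label{lem:cert}
The problem $\CSP_\ell(\rho)$ belongs to $\BP$. If an $\ell$-solution exists, one
can be found in time $n^{O(\log n)}$ times a polynomial in the input size.
\end{lemma}

\begin{proof}
A certificate consists of disjoint sets $X_0,Y_0\subseteq V$ of sizes
$\ell_1,\ell_2$, and a set $A\subseteq V$ of size at most
$\ell_2(\ell_1+\log n)$. It takes $O(\log^2n)$ bits. The verifier uses $X_0$ as
the set of roots and proceeds as follows.
\begin{enumerate}
\item Let $p$ be $1$ on $X_0$, $2$ on $Y_0$, and $0$ elsewhere.
\item While $p$ violates a constraint, take the first such constraint. Reject if
(R1) fails or if its demand $v$ has $p(v)\neq0$. Otherwise set
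\[
p(v)=\begin{cases}2&\text{if }v\in A\cup\spn\bigl(A\cup p^{-1}(2)\bigr),\\
1&\text{otherwise.}\end{cases}
\]
\item Accept if $p$ meets the lower bound $\ell$.
\end{enumerate}
The loop assigns at most $n$ labels, and the verifier accepts only when $p$ is an
$\ell$-solution. A small $\ell$-solution is accepted at once, with $A=\emptyset$.
So assume that there is none, and let $s$, $T$, and $K$ be as above. Choose any
$X_0\subseteq T$ and $Y_0\subseteq K$ of the required sizes.

Consider the \emph{ideal run}, in which step~2 sets $p(v)=s(v)$ instead. By
Lemma~\ref{lem:demand}, it keeps $p\sqsubseteq s$ and never rejects in step~2. Its
final assignment is a solution that is $1$ on $X_0$, is $2$ on $Y_0$, and has at
least as many $0$s as $s$. So the ideal run accepts. Let $v_1,\dots,v_m$ be the
variables it labels in step~2, in order. Let $K_i\subseteq K$ be the set
$p^{-1}(2)$ just before $v_i$ is labelled.

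We choose $A$ by scanning this sequence backwards. Start with
$A_{m+1}=\emptyset$ and, for $i=m,\dots,1$, put
\[
A_i=\begin{cases}
A_{i+1}\cup\{v_i\}&\text{if $s(v_i)=2$ and $v_i\notin\spn(A_{i+1}\cup K_i)$,}\\
A_{i+1}&\text{otherwise.}\end{cases}
\]
Let $A=A_1\subseteq K$. If $v_i\in A$, then the members of $A$ with a larger
index form $A_{i+1}$, and those with a smaller index lie in $K_i$. Hence
$A\setminus\{v_i\}\subseteq A_{i+1}\cup K_i$, and so
$v_i\notin\spn(A\setminus\{v_i\})$. Thus $A$ is independent, and it has the
permitted size by Lemma~\ref{lem:double}.

With this certificate, the verifier reproduces the ideal run. Suppose that the
two agree until $v_i$ is to be labelled. If $s(v_i)=2$, then $v_i\in A$ or
$v_i\in\spn(A_{i+1}\cup K_i)\subseteq\spn(A\cup K_i)$, and the verifier chooses
$2$. If $s(v_i)=1$, then $v_i\notin A$, and $v_i\notin\spn(A\cup K_i)$
by~\eqref{eq:span}, so the verifier chooses $1$. Hence it accepts.

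Trying all certificates gives the deterministic algorithm.
\end{proof}

\subsection{The Capped Min-Cut problem}

\begin{definition}
An instance of \emph{Capped Min-Cut} is an edge-coloured multigraph on a set $V$
of $n\geq2$ vertices, with a rational weight $\omega(e)\geq0$ for each edge and a
rational \emph{cap} $\kappa(y)\geq0$ for each colour. Let $g_y(X)$ be the total
weight of the edges of colour $y$ with exactly one end in $X$. Put
\[
h_y(X)=\min\{\kappa(y),g_y(X)\},\qquad h(X)=\sum_y h_y(X).
\]
The goal is to minimise $h(X)$ over $\emptyset\subsetneq X\subsetneq V$.
\end{definition}

Hedge cut is the case of unit weights and unit caps. We discard loops and colours
of cap $0$, and write $h_y(v)$ for $h_y(\{v\})$.

\begin{lemma}\label{lem:shrink}
For $n\geq448$, one can compute in polynomial time a list of edge sets with the
following property. Suppose that no singleton is optimal, and let $X$ be optimal.
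Then some listed set contains no edge cut by $X$, and contracting it leaves at
most $31n/32$ vertices.
\end{lemma}

\begin{proof}
Call a colour $y$ \emph{large} if $\sum_vh_y(v)\geq n\kappa(y)/4$. Let $S_0$ be
the set of the other colours, and let $\delta_0=\min_v\sum_{y\in S_0}h_y(v)$. We
consider the pair $(S,\delta)=(\{y\},\kappa(y))$ for each large $y$, and the pair
$(S_0,\delta_0)$ if $\delta_0>0$.

\emph{The list.}
For each pair $(S,\delta)$, take a circle of circumference $\delta$ and process
the colours $y\in S$ in turn. Choose a point $a_y$, and give each vertex $v$ the
half-open arc $I_y(v)$ that starts at $a_y$ and has length
$\min\{h_y(v),\delta\}$. The point $a_y$ is chosen to maximise the sum over $v$
of the length of the part of $I_y(v)$ not covered by earlier arcs of $v$. This
sum is continuous and piecewise linear in $a_y$. Its breakpoints occur where an
end of a new arc meets an end of an earlier one, so a maximiser can be found in
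polynomial time.

As $h_y(v)\leq g_y(\{v\})$, we can divide $I_y(v)$ into pieces, one for each edge
$e$ of colour $y$ at $v$, of length at most $\omega(e)$. For a point $t$ of the
circle, let $E_t$ be the set of edges that have a piece containing $t$. There are
polynomially many distinct sets $E_t$. We list every set obtained from one of
them by deleting all edges of at most $14$ colours and at most $14$ further
edges.

\emph{A good pair.}
Call $y$ \emph{saturated} if $g_y(X)\geq\kappa(y)$, and let $Q$ be the set of
saturated colours. We claim that some pair $(S,\delta)$ satisfies
\begin{equation}\label{eq:good}
\sum_{y\in S}h_y(X)\leq\delta
\qquad\text{and}\qquad
\sum_v\Bigl|\bigcup_{y\in S\setminus Q}I_y(v)\Bigr|\geq\frac{n\delta}{4},
\end{equation}
where $|\cdot|$ denotes length. If a large colour $y$ is not saturated, then
$(\{y\},\kappa(y))$ is such a pair.

Otherwise, let $W$ be the total cap of the large colours. For every vertex $v$,
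\[
W+\sum_{y\in S_0}h_y(X)=h(X)<h(\{v\})\leq W+\sum_{y\in S_0}h_y(v).
\]
So $\delta_0>0$, and the first inequality of~\eqref{eq:good} holds for
$(S,\delta)=(S_0,\delta_0)$. Let $u_v$ be the length of the part of the circle
that no arc of $v$ covers at the end. When $y$ was processed, a uniformly random
$a_y$ would have added at least $\sum_vu_v|I_y(v)|/\delta$ to the covered length
in expectation, and our choice did at least as well. Summing over $y$ and using
$\sum_y|I_y(v)|\geq\delta$, we get $\sum_v(\delta-u_v)\geq\sum_vu_v$. Thus the
total covered length is at least $n\delta/2$. The colours in $S_0\cap Q$ are not
large, so their arcs have total length at most
\[
\frac n4\sum_{y\in S_0\cap Q}\kappa(y)
\leq\frac n4\sum_{y\in S_0}h_y(X)\leq\frac{n\delta}{4}.
\]
This proves the second inequality of~\eqref{eq:good}.

\emph{A good point.}
Fix a pair satisfying~\eqref{eq:good} and choose $t$ uniformly at random. Let
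$f(t)$ count the vertices $v$ with $t\in I_y(v)$ for some $y\in S\setminus Q$.
Then $\mathbb{E}f\geq n/4$. Let $b(t)$ be the number of saturated colours
occurring in $E_t$, plus the number of edges of $E_t$ that have an unsaturated
colour and are cut by $X$. All arcs of a colour $y$ start at $a_y$ and have
length at most $\kappa(y)$, and each edge has at most two pieces. Hence
\[
\mathbb{E}b\leq\frac1\delta\Bigl(\sum_{y\in S\cap Q}\kappa(y)
+2\sum_{y\in S\setminus Q}g_y(X)\Bigr)\leq2.
\]
So some $t$ satisfies $f(t)-nb(t)/16\geq n/8$. As $f(t)\leq n$, this gives
$f(t)\geq n/8$ and $b(t)\leq14$.

Delete from $E_t$ the colours and edges counted by $b(t)$. The resulting set is
on the list, contains no edge cut by $X$, and covers at least $n/8-28$ vertices.
Contracting it reduces the number of vertices by at least $n/16-14\geq n/32$.
\end{proof}

\begin{lemma}\label{lem:capped}
Capped Min-Cut can be solved deterministically in time $m^{O(\log n)}$, where $m$
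is the input size.
\end{lemma}

\begin{proof}
For $n<448$, use exhaustive search. Otherwise, evaluate all singletons, and
recurse on every contraction from Lemma~\ref{lem:shrink} that leaves between $2$
and $31n/32$ vertices. Return the best set found. A cut of a contracted instance
is a cut of the original instance with the same value. By
Lemma~\ref{lem:shrink}, either a singleton is optimal or an optimal cut survives
in one of the contractions. The recursion has polynomial branching and depth
$O(\log n)$.
\end{proof}

\subsection{Reduction to the Capped Min-Cut problem}

\begin{lemma}\label{lem:tocapped}
For every $d\geq3$, the problem $\VCSPs(\Gfin)$ reduces in polynomial time to
polynomially many instances of Capped Min-Cut.
\end{lemma}

\begin{proof}
We may assume that there are at least $d$ variables. Let $\kappa(y)$ be the total
weight of the constraints $\mu(y)$. Regard each constraint
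$c\cdot\gamma(y,x,z)$ as an edge $xz$ of colour $y$ and weight $c$. An assignment
$s$ with $X=s^{-1}(1)$ then has value
\[
\sum_{y:\,s(y)\neq0}\kappa(y)+\sum_{y:\,s(y)=0}g_y(X).
\]
Try all choices of distinct variables $r_a$, for $a\in D\setminus\{1\}$, where
$r_a$ is to receive label $a$. Let $R$ be the set of these variables. An
assignment respecting this choice is surjective exactly when
$X\subseteq V\setminus R$ is non-empty.

For fixed $X$, the remaining labels can be optimised separately. A variable
$y\notin R$ contributes $\kappa(y)$ if $y\in X$, and
$\min\{\kappa(y),g_y(X)\}$ otherwise. The variable $r_0$ contributes
$g_{r_0}(X)$, and the other members of $R$ contribute a constant.

Merge $R$ into one vertex $r$, and delete the colours $r_a$ with $a\neq0$. Set
the cap of $r_0$ to the total weight of the edges of that colour. For each
$y\notin R$, add an edge $yr$ of colour $y$ and weight $\kappa(y)$. In the
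resulting instance of Capped Min-Cut, $h(X)$ is the best value attainable with
$s^{-1}(1)=X$, up to the constant. Since $h$ is invariant under complementation,
it has an optimal set that avoids $r$.
\end{proof}

\section{Conclusions}

The surjective CSP of one $4$-ary relation on three labels is $\BP$-complete.
Under Hypothesis~\ref{hyp}, the dichotomy for surjective VCSPs is therefore
confined to the Boolean domain, and this remains so with only hard constraints
or only finite costs.

Three questions remain. First, is every surjective CSP either NP-hard or solvable
in quasi-polynomial time? Second, can the failure of the dichotomy be derived
from $\mathrm{P}\neq\mathrm{NP}$ alone? Third, our construction ties two
consequences to the same pair of variables, and so uses arity four. We do not
know whether intermediate problems occur for binary relations, and in particular
for surjective graph homomorphisms.

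\end{document}
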